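# The moduli of terminal Fano threefolds and the birational rigidity of conic bundles

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

**(0.1).** The Verra threefold, a divisor of bidegree (2,2) in $\mathbf P^2\times\mathbf P^2$, is a conic bundle in two different ways. This fact underlies Verra's counterexample to the Prym–Torelli theorem [Ve] and Iliev's study of the theta divisor [Il]. Here we ask which conic bundles $X\to S$ can have a second Mori fibre structure at all.

Let $\Delta$ be the discriminant. By Sarkisov's theorem [Sa], there is no second structure if $|4K_S+\Delta|\neq\emptyset$. Over the plane this means $\deg\Delta\ge12$, and Brown, Corti and Zucconi conjectured that degree 9 suffices [BCZ]. The difficult Sarkisov links pass through terminal Fano threefolds. These are bounded (see [BCZ], [PS]) but not classified. For general conic bundles we exclude all these links at once, by comparing the number of moduli with the dimension of the intermediate jacobian.

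**(0.2).** In section 2 we prove that *a family of terminal Fano threefolds $Y$ with finite automorphism groups has at most*
$$\dim J(Y)+17-\operatorname{rank}\operatorname{Cl}(Y)$$
*moduli* (Theorem 2.1). The bound is sharp. The closest earlier result is the formula of Brown and Fatighenti [BF], which requires quotient singularities and a K3 surface in $|-K_Y|$. Neither can be assumed in the middle of a Sarkisov link. Our use of a vanishing theorem follows Namikawa [Na] and Sano [San].

**(0.3).** In sections 3 and 4 we deduce a criterion for rigidity. *Let $\Delta$ be smooth, let $2K_S+\Delta$ be nef and big, and let $-K_S\cdot(2K_S+\Delta)\ge6$. If $(S,\Delta)$ is very general, then $X$ is birationally rigid if and only if $S$ has no ruling whose fibres meet $\Delta$ in five points* (Theorem 3.1 and Corollary 4.1).

Over the plane the answer is complete. *The conic bundle ramified along a very general curve of degree $d$ and of any geometric genus $g\ge1$ is birationally rigid if and only if $d\ge8$* (Theorem 4.2). So for general conic bundles the threshold is 8, below the conjectured 9. We also show that 4 cannot be replaced by 3 in Sarkisov's theorem (4.4). For another use of the generality of the discriminant, see Kollár [Ko].

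**(0.4).** Rationality is a deformation invariant of compact complex surfaces, but not of fourfolds [HPT]. For threefolds the failure is known for stable rationality [HKT]. In section 5 we let the nodes of a discriminant collide, and prove that *rationality is not a deformation invariant of compact complex threefolds, or of smooth proper algebraic spaces of dimension three* (Theorem 5.1). The fibres of our family are not projective, and we do not settle the question for projective families.

## 1. Preliminaries

**(1.1). Conic bundles** (see [Pr]). We work over $\mathbf C$. A *Mori conic bundle* is a three-dimensional Mori fibre space $X'\to S'$ over a rational surface. It is *standard* if $X'$ is smooth. The surface $S'$ has Du Val singularities [MP].

The generic fibre defines a class $\alpha\in\operatorname{Br}\mathbf C(S')$. Outside a finite subset of $S'$, the discriminant $\Delta'$ is the ramification divisor of $\alpha$, and the double cover $\tilde\Delta'\to\Delta'$ is its residue.

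A birational map of Mori fibre spaces is *square* if it induces an isomorphism of generic fibres. We call $X\to S$ *birationally rigid* if every Mori fibre space birational to $X$ is square birational to $X\to S$.

A *pair* $(S,\Delta)$ is a smooth projective rational surface with a non-empty smooth curve on it. We call the pair *minimal* if $2K_S+\Delta$ is nef and big. A *ruling* is a morphism to $\mathbf P^1$ with general fibre $R\cong\mathbf P^1$. It is *$n$-secant* if $\Delta\cdot R=n$.

**(1.2) Lemma.** *Let $X\to S$ be a standard conic bundle whose pair $(S,\Delta)$ is minimal.*

*(a) A square map from $X$ to another such conic bundle induces an isomorphism of pairs.*

*(b) Let $p:W\to S$ be a birational morphism of smooth surfaces, and let $\Delta_W$ be the ramification divisor of $\alpha$ on $W$. Every ruling of $W$ has $\Delta_W\cdot R\ge5$. If equality holds, the ruling descends to $S$.*

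*(c) The group $\operatorname{Aut}(S,\Delta)$ is finite.*

**Proof.** The cover of $\Delta$ is étale. By the reciprocity law of [AM], $\alpha$ is therefore unramified along exceptional curves, and $\Delta_W$ is the proper transform of $\Delta$. Since $\Delta$ is smooth,
$$2K_W+\Delta_W=p^*(2K_S+\Delta)+G,\qquad G\ge K_{W/S},$$
and the support of $G$ is exactly the exceptional locus.

In (a), apply this on a common resolution of the two bases. By the negativity lemma the two divisors $G$ coincide, so the two morphisms contract the same curves.

In (b), we have $\Delta_W\cdot R=4+(2K_S+\Delta)\cdot p_*R+G\cdot R$. The middle term is positive. The last is non-negative, and vanishes only if the ruling descends.

Part (c) holds because $K_S+\Delta$ is big, so the pair is of log general type. **q.e.d.**

**(1.3). Sarkisov links** (see [Co1], [Co2]). A birational map of Mori fibre spaces is a composition of links. A link starting from a Mori conic bundle $X'\to S'$ lies over a contraction $S'\to Z$. If $\dim Z=2$, the link is square.

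Otherwise $\rho(X'/Z)=2$, and the link is the two-ray game over $Z$. This is a sequence of inverse flips, flops and flips between $\mathbf Q$-factorial terminal threefolds, followed by a $K$-negative extremal contraction.

**(1.3.1). Links over a curve.** The small modifications do not affect the generic fibre $V$ of $X'\to Z$. Hence $V$ is a del Pezzo surface of Picard rank 2 and degree $8-\Delta'\cdot R$.

Suppose that $\Delta'\cdot R\ge6$. Then the degree is 2 or 1. The Geiser or Bertini involution $\iota$ of $V$ acts as $-1$ on $K_V^\perp$, so it exchanges the two extremal rays. The link is therefore $\iota$ followed by a square map.

**(1.3.2). Five-secant rulings.** Suppose that some model of the base has a 5-secant ruling. We then get a relatively minimal conic bundle over $\mathbf C(t)$ with $K^2=3$. By [Is] it is a cubic surface containing a line. Contracting the line gives a quartic del Pezzo surface of Picard rank 1. A relative minimal model program now produces a Mori fibre space over $\mathbf P^1$, so the conic bundle is not rigid.

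**(1.3.3). Links over a point.** Here $\rho(S')=1$. Both ends of the game are $K$-negative, so $-K$ lies in the interior of the union of the nef cones of the successive models. Thus on one of the models $-K$ is ample or defines a small contraction. The anticanonical model $Y$ is a terminal Fano threefold, isomorphic to $X'$ in codimension one. We call it the *midpoint* of the link. It need not be $\mathbf Q$-factorial.

**(1.4). Hodge numbers.** For a variety $V$ put
$$e_p(V)=\sum_k(-1)^k\dim\operatorname{Gr}_F^pH^k_c(V).$$
These numbers are additive, and $e_p(V)=0$ if $\dim V<p$. If $V$ is the complement of a simple normal crossing divisor $D$ in a projective manifold, then
$$\chi\bigl(\Omega^p(\log D)(-D)\bigr)=(-1)^pe_p(V).$$

Let $\tilde Y\to Y$ be a log resolution of a terminal Fano threefold, with exceptional components $D_i$. These components are uniruled, and additivity gives
$$e_2(Y)=\operatorname{rank}\operatorname{Cl}(Y)-\dim J(Y),\qquad \dim J(Y):=h^{2,1}(\tilde Y)-\sum h^{1,0}(D_i).$$

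**(1.5). Terminal points** (see [Re, 6.4 and §10]). Let $x\in Y$ be a terminal singular point of index $r$, with index one cover $U$. Let $T_x$ be a general local anticanonical divisor through $x$. Its preimage is a surface $T_x^\sharp=\{z=0\}\subset U$, where $\mu_r$ acts on $z$ by a primitive character.

Both surfaces are Du Val, and they coincide if $r=1$. For $r>1$ the possibilities are as follows.

| type | $T_x^\sharp$ | $T_x$ | indices in the basket |
|---|---|---|---|
| $cA/r$ | $A_{k-1}$ | $A_{rk-1}$ | $r$ ($k$ times) |
| $cAx/2$ | $A_{2k-1}$ | $D_{k+2}$ | $2,2$ |
| $cAx/4$ | $A_{2k-2}$ | $D_{2k+1}$ | $4$, and $2$ ($k-1$ times) |
| $cD/2$ | $D_{k+1}$ | $D_{2k}$ | $2$ ($k\ge2$ times) |
| $cD/3$ | $D_4$ | $E_6$ | $3,3$ |
| $cE/2$ | $E_6$ | $E_7$ | $2,2,2$ |

Put $l_x=\sum b_i(r_i-b_i)/2r_i$, summed over the basket of $x$. Then $l_x\le\sum r_i/8$. For a terminal Fano threefold, Reid's Riemann–Roch formula reads
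$$\chi(Y,-K_Y)=\tfrac12(-K_Y)^3+3-\sum_x l_x.\tag{1.5.1}$$

## 2. The number of moduli of a terminal Fano threefold

**(2.1) Theorem.** *Let $\mathcal Y\to B$ be a flat projective family of terminal Fano threefolds over an irreducible variety. Assume that the general fibre $Y$ has finite automorphism group, and that no isomorphism class occurs uncountably often. Then*
$$\dim B\le17-e_2(Y)=\dim J(Y)+17-\operatorname{rank}\operatorname{Cl}(Y).$$

Equality holds for smooth sextic double solids, where $68=52+17-1$. The proof occupies the rest of this section.

**(2.2). The sheaf $\mathcal F$.** Let $\mathcal I\subset\mathcal O_Y(-K_Y)$ be the subsheaf of sections vanishing at the Gorenstein singular points. Choose a projective resolution $q:\tilde Y\to Y$, an isomorphism over the smooth locus $Y^\circ$, such that:

- $D=q^{-1}(\operatorname{Sing}Y)=\sum D_i$ is a simple normal crossing divisor;
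- $q^*\mathcal I$ is invertible modulo torsion;
- $-G$ is $q$-ample for some effective divisor $G$ supported on $D$.

Define
$$\mathcal F=\Omega^2_{\tilde Y}(\log D)\bigl(\lceil-q^*K_Y\rceil-D\bigr).$$
We have $T_{\tilde Y}(-\log D)=\Omega^2_{\tilde Y}(\log D)(-K_{\tilde Y}-D)$, and the discrepancies are positive. Hence $T_{\tilde Y}(-\log D)\subset\mathcal F$, with equality over $Y^\circ$. In particular,
$$H^0(\mathcal F)\subset H^0(Y^\circ,T_{Y^\circ})=0.$$

We use the following vanishing theorem [AMPW]. Let $A$ be an ample $\mathbf Q$-divisor on a projective $n$-fold which is smooth, and let its fractional part be supported on a simple normal crossing divisor $D$. Then
$$H^j\bigl(\Omega^p(\log D)(\lceil A\rceil-D)\bigr)=0\quad\text{for }p+j>n.$$
Taking $A=-q^*K_Y-\epsilon G$ gives $H^2(\mathcal F)=H^3(\mathcal F)=0$. Therefore
$$h^1(\mathcal F)=-\chi(\mathcal F).\tag{2.2.1}$$

**(2.3). Reduction to the singular points.** The system $|-K_Y|$ may be empty, so we twist it. Fix an ample Cartier divisor $H$. For $m\gg0$, let $T\sim-K_Y+mH$ be defined by a general section of $\mathcal I(mH)$. The surface $T$ is smooth on $Y^\circ$, and its germs $T_x$ at the singular points are as in (1.5). Write
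$$q^*T=\tilde T+\sum t_iD_i.$$
All the $t_i$ are positive. Since $\tilde T$ is a general member of a free system, $E=D+\tilde T$ has simple normal crossings.

For $0\le a<1$ put
$$D_a=\sum_{at_i\in\mathbf Z}D_i,\qquad L_a=\mathcal O_{\tilde Y}\Bigl(\sum\lfloor at_i\rfloor D_i\Bigr),\qquad \mathcal Q_a=\Omega^2_{\tilde Y}(\log E)\otimes L_a|_{D_a}.$$
Only finitely many $\mathcal Q_a$ are non-zero. Let $\gamma_x$ be the sum, over all $a$, of the Euler characteristics of their parts lying over $x$.

Consider the chain of sheaves
$$\Omega^2(\log D)(-D)\ \subset\ \Omega^2(\log E)(-D)\ \subset\ \Omega^2(\log E)\bigl(\lceil q^*T\rceil-E\bigr)\ \subset\ \mathcal F(mq^*H).$$
The first has Euler characteristic $e_2(Y)$. We compute the three quotients.

(i) By the residue sequence, the first quotient is $\Omega^1_{\tilde T}(\log D)(-D)$. Its Euler characteristic is $-e_1(T)$. Comparing $T$ with its minimal resolution, and writing $\mu$ for the Milnor number, we get
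$$-e_1(T)=K_T^2-10\chi(\mathcal O_T)+\sum_x\mu(T_x).$$

(ii) The sheaves $\Omega^2(\log E)\otimes L_a$ filter the second quotient, with graded pieces $\mathcal Q_a$. This quotient contributes $\sum\gamma_x$.

(iii) The third quotient is $\omega_{\tilde T}(\lceil q^*T\rceil)$. Its Euler characteristic is
$$\chi\bigl(K_{\tilde Y}+\tilde T+\lceil q^*T\rceil\bigr)-\chi\bigl(K_{\tilde Y}+\lceil q^*T\rceil\bigr).$$
Neither of these line bundles has higher direct images on $Y$, by Kawamata–Viehweg vanishing. The pair $(Y,T)$ is canonical, because $T$ is Du Val and $K_Y+T$ is Cartier. So the direct images are $\mathcal O_Y(K_Y+2T)$ and $\mathcal O_Y(K_Y+T)$.

Now $K_T^2=m^2H^2\cdot(mH-K_Y)$ and $\chi(\mathcal O_T)=\chi(mH)+1$. Adding the contributions gives
$$\begin{aligned}\chi\bigl(\mathcal F(mq^*H)\bigr)={}&e_2(Y)+m^2H^2\cdot(mH-K_Y)-10\bigl(\chi(mH)+1\bigr)\\&+\chi(2mH-K_Y)-\chi(mH)+\sum_x\bigl(\mu(T_x)+\gamma_x\bigr).\end{aligned}\tag{2.3.1}$$

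**(2.4) Lemma.** *At every singular point $x$, we have $|\gamma_x|\le\mu(T_x^\sharp)$ and $\mu(T_x)+\gamma_x\ge l_x$.*

**Proof.** The function $\varphi=z^r$ on $(Y,x)$ has divisor $rT$. Its Milnor fibre $M$ is isomorphic to $\{z=\epsilon\}\subset U$. This is the Milnor fibre of $T_x^\sharp$, a bouquet of $\mu(T_x^\sharp)$ two-spheres.

Near $q^{-1}(x)$, the section $d\varphi/\varphi$ of $\Omega^1(\log E)$ vanishes nowhere. Let $\Omega^1_\varphi$ be the quotient by it, and put $\Omega^p_\varphi=\Lambda^p\Omega^1_\varphi$. We have an exact sequence
$$0\to\Omega^1_\varphi\to\Omega^2(\log E)\to\Omega^2_\varphi\to0.$$
Steenbrink's description of the Hodge filtration on the Milnor fibre ([St1, §3], [St2, §2]) gives, over $x$,
$$H^j\bigl(D_a,\Omega^p_\varphi\otimes L_a\bigr)\cong\operatorname{Gr}_F^pH^{p+j}(M)_\lambda,\qquad\lambda=e^{\pm2\pi ia/r}.$$
The subscript denotes the monodromy eigenspace. The sign depends on a convention and does not matter, since $\lambda$ and $\bar\lambda$ have equal multiplicities.

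So the part of $\mathcal Q_a$ over $x$ has Euler characteristic
$$\dim\operatorname{Gr}_F^2H^2(M)_\lambda-\dim\operatorname{Gr}_F^1H^2(M)_\lambda.$$
Let $\nu$ be the number of eigenvalues on $H^2(M)$ with argument in $[0,2\pi/r)$. We conclude that
$$|\gamma_x|\le\nu\le\mu(T_x^\sharp).$$

For $r=1$ this proves the lemma, since $l_x=0$. For the types $cA/r$, $cD/2$, $cD/3$ and $cE/2$, the table gives
$$\mu(T_x)-\mu(T_x^\sharp)=k(r-1),\quad k-1,\quad 2,\quad 1.$$
The corresponding values of $l_x$ are at most $kr/8$, $k/4$, $3/4$ and $3/4$. So the lemma holds in these cases too.

For the types $cAx/2$ and $cAx/4$, the equivariant Morse lemma lets us write $U$ as $y_1^2+y_2^2=f(z,w)$. The generator of $\mu_r$ acts on $(y_1,y_2)$ by $(1,-1)$ or by $(i,-i)$, respectively.

The surface $M$ is fibred in affine conics over the $w$-disc. The group $H_2(M)$ is generated by spheres lying over arcs which join the $n=\mu(T_x^\sharp)+1$ roots of $f(\epsilon,w)$. This identifies it with the lattice of degree zero combinations of the roots.

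The monodromy of $\varphi$ is transport along an arc of angle $2\pi/r$ in the $z$-line, followed by a generator of $\mu_r$. The generator exchanges $y_1+iy_2$ and $y_1-iy_2$ up to scalars, so it reverses the circle in each conic. Hence the monodromy is minus a permutation of the roots.

A cycle of length $c$ contributes $\lfloor c/2\rfloor$ eigenvalues with argument in $[0,\pi)$. Thus $\nu\le\lfloor n/2\rfloor$. It follows that $\mu(T_x)-\nu$ is at least $2$ for $cAx/2$, and at least $k+2$ for $cAx/4$. In these two cases $l_x\le1/2$ and $l_x\le(k+1)/4$. **q.e.d.**

**(2.5). Proof of Theorem (2.1).** All terms of (2.3.1) except the last sum are polynomials in $m$. The last sum is bounded by (2.4), so it is constant. We may therefore put $m=0$. By (2.4) and (1.5.1),
$$\chi(\mathcal F)\ \ge\ e_2(Y)-21+\chi(-K_Y)+\sum l_x\ =\ e_2(Y)-18+\tfrac12(-K_Y)^3.$$
Since $(-K_Y)^3>0$ and $\chi(\mathcal F)$ is an integer, (2.2.1) gives
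$$h^1(\mathcal F)\le17-e_2(Y).$$

After a generically finite base change and shrinking, $B$ is smooth and affine, and the resolution of (2.2) exists in the family. The Kodaira–Spencer map of the family $\mathcal Y^\circ\to B$ of smooth loci factors through $H^1(T_{\tilde Y}(-\log D))$, and hence through $H^1(\mathcal F)$.

Suppose that $\dim B>h^1(\mathcal F)$. After shrinking again, some nowhere zero vector field on $B$ has zero Kodaira–Spencer class. It lifts to $\mathcal Y^\circ$, and the lift extends to $\mathcal Y$ by normality. Its flow identifies the fibres over an integral curve. This gives uncountably many isomorphic fibres, a contradiction. **q.e.d.**

## 3. The Sarkisov links of a general conic bundle

**(3.1) Theorem.** *Consider a family of minimal pairs over an irreducible variety $B$, in which no isomorphism class occurs uncountably often. Assume that*
$$\dim B\ge p_a(\Delta)+15.$$
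*Let $(S,\Delta)$ be a very general member, and let $X\to S$ be any standard conic bundle with discriminant $\Delta$. Then $X$ is birationally rigid if and only if $S$ has no 5-secant ruling.*

*In that case $\operatorname{Bir}(X)$ is generated by square maps and by the Geiser and Bertini involutions of (1.3.1).*

**(3.2) Lemma.** *Let $X\to S$ be a standard conic bundle with minimal pair $(S,\Delta)$. Suppose that a Mori conic bundle $X'\to S'$, square birational to $X$, starts a link over a point with midpoint $Y$. Then:*

*(a) $e_2(Y)=3-p_a(\Delta)$;*

*(b) $\operatorname{Aut}(Y)$ is finite;*

*(c) $Y$ determines $(S,\Delta)$ up to countably many possibilities.*

**Proof.** (a) The number $e_2$ ignores curves. So $e_2(Y)=e_2(X')$, and we may delete finitely many fibres of $X'$. What remains is, up to curves, the union of a smooth $\mathbf P^1$-fibration over $S'\setminus\Delta'$ and one over $\tilde\Delta'$. Therefore
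$$e_2(X')=e_2(S')+e_1(S')-e_1(\Delta')+e_1(\tilde\Delta').$$
Here $e_2(S')=1$ and $e_1(S')=\rho(S')=1$.

The components of $\Delta$ have genera $g_i\ge1$, since they carry non-trivial étale double covers. None of them is contracted on $S'$, so $\Delta'$ is birational to $\Delta$. An irreducible curve of geometric genus $g$ has $e_1=1-g$, and the covers have genera $2g_i-1$. Hence
$$e_2(X')=2-\sum(g_i-1)=3-p_a(\Delta).$$

(b) The group $\operatorname{Aut}(Y)$ is linear algebraic. If it is infinite, it contains a subgroup $\Gamma$ isomorphic to $\mathbf G_a$ or $\mathbf G_m$, which acts trivially on $\operatorname{Cl}(Y)$. The map $Y\dashrightarrow S'$ is given by a complete linear system of Weil divisors, so $\Gamma$ acts on $X$ by square maps.

By (1.2)(a) and (1.2)(c), the divisible group $\Gamma$ acts trivially on $S$. So it acts faithfully on the generic fibre of $X\to S$. A conic with such an action has a rational point. This contradicts $\Delta\ne\emptyset$.

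(c) The map $Y\dashrightarrow S'$ is determined by an element of the countable group $\operatorname{Cl}(Y)$. In turn it determines $(S,\Delta)$, by (1.2)(a). **q.e.d.**

**(3.3). Proof of Theorem (3.1).** Let $k$ be a countable algebraically closed field of definition of the family. Take a point $b\in B$ lying on no proper $k$-subvariety, and let $(S,\Delta)$ be the pair over $b$.

Suppose that some $X'\to S'$, square birational to $X$, starts a link over a point with midpoint $Y$. All these varieties and maps are defined over a finitely generated extension of $k(b)$. They spread out to families with the same properties over a variety $B'$ dominating $B$. After passing to a locally closed subvariety, we may assume that $B'\to B$ is dominant and quasi-finite.

By (3.2)(b) and (3.2)(c), Theorem (2.1) applies to the family of midpoints. By (3.2)(a) it gives
$$\dim B=\dim B'\le p_a(\Delta)+14,$$
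a contradiction. So no such link exists.

Now assume that $S$ has no 5-secant ruling. Factor a birational map from $X$ to a Mori fibre space into links, and consider a link whose source is square birational to $X$. It does not lie over a point. If it lies over a surface, it is square. If it lies over a curve, then $\Delta'\cdot R\ge6$ by (1.2)(b). By (1.3.1) it is then a Geiser or Bertini involution followed by a square map.

In both cases the target is again square birational to $X$. Induction on the number of links proves rigidity, and also the statement about $\operatorname{Bir}(X)$. The converse is (1.3.2). **q.e.d.**

## 4. Conic bundles over the plane and over del Pezzo surfaces

**(4.1) Corollary.** *Let $(S,\Delta)$ be a minimal pair which is very general in a component of its deformation space. If*
$$-K_S\cdot(2K_S+\Delta)\ge6,$$
*then the conclusions of Theorem (3.1) hold.*

**Proof.** By (1.2)(c) the pair has no infinitesimal automorphisms. So, after shrinking, an algebraic miniversal family contains each isomorphism class only finitely often. Each of its components has dimension at least
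$$-\chi\bigl(T_S(-\log\Delta)\bigr)=\chi(N_\Delta)-\chi(T_S)=p_a(\Delta)+9-K_S\cdot(2K_S+\Delta).$$
Minimality holds on a dense open subset of our component. Indeed, nefness can be tested on the components of one effective multiple of $2K_S+\Delta$. Thus (3.1) applies. **q.e.d.**

Let $C$ be an irreducible nodal plane curve of degree $d$ and geometric genus $g\ge1$. Let $S$ be the blow-up of the nodes, and let $\Delta$ be the proper transform of $C$. Every non-trivial étale double cover of $\Delta$ determines a standard conic bundle over $S$, unique up to square equivalence ([AM], [Sa]). We say that it is *ramified along $C$*.

**(4.2) Theorem.** *Let $C$ be a very general plane curve of degree $d$ and geometric genus $g\ge1$. A conic bundle ramified along $C$ is birationally rigid if and only if $d\ge8$.*

**Proof.** Let $h$ be the class of a line. Then $2K_S+\Delta\sim(d-6)h$.

Suppose that $d\ge8$. The pair is minimal, and isomorphisms of pairs are projective equivalences. The Severi variety has dimension $3d+g-1$. A slice to the orbits of $\mathrm{PGL}_3$ therefore has dimension $g+3d-9\ge g+15$. Every ruling has
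$$\Delta\cdot R=4+(d-6)\,h\cdot R\ge6.$$
So the conic bundle is rigid by (3.1).

Suppose that $d\le7$. In the following three cases the lines through a point give a 5-secant ruling, and (1.3.2) applies:

- $d=7$, and the point is a node of $C$;
- $d=6$, and the point is general on $C$;
- $d=5$, and the point is general in the plane.

If $d\le4$, the lines through a point of $C$ give a conic bundle over $\mathbf C(t)$ with at most three singular fibres. It is rational by [Is].

It remains to consider a general smooth septic. According to the parity of the cover, the conic bundle is birational to an intersection of three quadrics in $\mathbf P^6$ or to a Pfaffian Fano threefold in $\mathbf P(1^6,2)$. Both are Mori fibre spaces over a point [BCZ, §3.4]. **q.e.d.**

**(4.3) Corollary.** *Let $S$ be a del Pezzo surface of degree at least 6. Let $\Delta$ be a smooth curve, very general in its linear system, with $3K_S+\Delta$ nef. Then every standard conic bundle with discriminant $\Delta$ is birationally rigid.*

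**Proof.** The surface $S$ has no deformations. The class $2K_S+\Delta=(3K_S+\Delta)-K_S$ is ample, and its degree against $-K_S$ is at least $K_S^2\ge6$. Every ruling has $\Delta\cdot R\ge-3K_S\cdot R=6$. Now apply (4.1). **q.e.d.**

Generality cannot be dropped from (4.2). The double cover of $\mathbf P^1\times\mathbf P^2$ branched in a smooth divisor of bidegree (2,4) has an octic discriminant, and it is also a Mori fibre space over $\mathbf P^1$. Nor does (4.3) extend to all conic bundles, as the next result shows.

**(4.4) Proposition.** *There is a standard conic bundle over a quartic del Pezzo surface, with $3K_S+\Delta\sim0$, which is not birationally rigid.*

**Proof.** Let $S=\{\sum z_i^2=\sum\lambda_iz_i^2=0\}\subset\mathbf P^4$, with distinct $\lambda_i$. Let $q_0,\dots,q_4$ be general ternary quadratic forms, and put
$$X=\Bigl\{\sum q_i(x)z_i=0\Bigr\}\subset S\times\mathbf P^2.$$
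By the Bertini and Lefschetz theorems, $X\to S$ is a standard conic bundle with $\rho(X)=7$. Its discriminant is a cubic section of $S$, so $\Delta\sim-3K_S$.

The generic fibre $C$ of $X\to\mathbf P^2$ is an intersection of two quadrics in $\mathbf P^3$. It has a rational point, given by any line of $S$, and $\operatorname{rank}\operatorname{Pic}(C)\le6$. Hence $C$ is isomorphic to $\operatorname{Pic}^2(C)$, the curve of rulings of the quadrics containing $C$. So $X$ is birational to the double cover $P$ of $\mathbf P^1\times\mathbf P^2$ given by
$$y^2=\sum_iq_i(x)^2\prod_{j\ne i}(\lambda-\lambda_j).$$

The five products form a basis of the binary quartics, and the squares have codimension two among all quartics. As the $q_i$ are general, only finitely many fibres of $P\to\mathbf P^2$ are reducible. Therefore $\operatorname{rank}\operatorname{Cl}(P)\le7$.

The fibres of $P\to\mathbf P^1$ over the five points $\lambda_i$ are reducible. So the vertical divisors of this projection span a subgroup of rank at least 6. Its generic fibre is a smooth del Pezzo surface of degree 2, which must then have Picard rank 1. Thus $X$ is birational to a Mori fibre space over $\mathbf P^1$. **q.e.d.**

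## 5. Nodal conic bundles and the deformation of rationality

The nodes of $C$ in (4.2) do not affect the class $2K_S+\Delta$, whereas a point of higher multiplicity lowers it. We now show that nodes can collide into such a point within a smooth family of threefolds.

**(5.1) Theorem.** *There is a proper holomorphic submersion $\mathcal X\to\mathbb D$ onto a disc, whose fibres are Moishezon threefolds, such that:*

*(a) $X_0$ is rational;*

*(b) for every $t\ne0$, the fibre $X_t$ is birational to a birationally rigid conic bundle, and so is not rational.*

*The family is induced by a smooth proper morphism of algebraic spaces over a smooth curve.*

**(5.2). The construction.** Let $u,v,w$ be coordinates on $\mathbf P^2$, and put
$$Q=w^2-uv,\qquad l_j=u-jv-j^2tw\quad(j=1,\dots,10).$$
Consider the $\mathbf P^2$-bundle over the plane with fibre coordinates $x_0,x_1,x_2$ of weights $5,4,0$. In it define
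$$V_t:\quad x_0^2-Qx_1^2=l_1\cdots l_{10}\,x_2^2.$$

The lines $l_j$ and $l_k$ meet at the point $p_{jk}=(-jkt:-(j+k)t:1)$. For $t\ne0$ these 45 points are distinct, and for $t=0$ they coincide. For small $t$ they lie off the conic $Q=0$, and all ten lines are transversal to that conic. Hence $V_t$ is smooth except at the points $x_0=x_1=0$ over the $p_{jk}$. Let $\Sigma$ be the set of these points in the total space.

Put $w=x_2=1$, and choose a branch of $\sqrt Q$ near $u=v=0$. With $\xi,\eta=x_0\pm\sqrt Q\,x_1$, the equation near $\Sigma$ becomes
$$\xi\eta=l_1\cdots l_{10}.$$
The toric variety $\xi\eta=z_1\cdots z_{10}$ has a classical small resolution, the closure of the graph of the functions $\xi/(z_1\cdots z_j)$. It is covered by ten affine spaces. The $j$-th has coordinates
$$a_j=\frac{\xi}{z_1\cdots z_{j-1}},\qquad b_j=\frac{\eta}{z_{j+1}\cdots z_{10}},\qquad z_k\ \ (k\ne j),$$
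with $z_j=a_jb_j$.

Pull this resolution back by $z_j=l_j$. The $j$-th chart becomes
$$a_jb_j=u-jv-j^2t,$$
on which $a_j,b_j,v,t$ are coordinates. So the pull-back is smooth over the $t$-disc. It is a proper modification and an isomorphism outside $\Sigma$. Gluing it to the complement of $\Sigma$ gives the submersion $\mathcal X\to\mathbb D$. Each fibre $X_t$ is a small resolution of $V_t$.

The set $\Sigma$ is a union of sections through one point. After an étale base change near $t=0$, the function $\sqrt Q$ has a regular branch along $\Sigma$. The construction then takes place on an étale neighbourhood of $\Sigma$, and yields a smooth proper algebraic space.

**(5.3). Proof of (a).** On $V_0$ put $w=x_2=1$ and
$$s=u/v,\qquad x=x_0/v^5,\qquad y=x_1/v^5,\qquad z=vy.$$
These four functions generate the function field, and the equation becomes
$$(x+y)(x-y)+sz^2=\prod_{j=1}^{10}(s-j).$$
So the field is generated by $s$, $z$ and $x+y$.

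**(5.4). Proof of (b).** Let $t\ne0$. Let $S$ be the blow-up of the 45 points $p_{jk}$, with exceptional curves $E_{jk}$. Absorbing the equations of these curves into $x_2$ gives a smooth conic bundle over $S$, birational to $V_t$.

Its discriminant $\Delta$ is the union of the conic and the ten proper transforms of the lines, which are now disjoint. The double cover of each component is branched where that component meets the others. So none of these covers splits, and the conic bundle is standard. Finally,
$$\Delta\sim12h-2\sum E_{jk},\qquad 4K_S+\Delta\sim2\sum E_{jk}\ge0.$$
By Sarkisov's theorem ([Sa], [Co2, §4]), a standard conic bundle with $|4K_S+\Delta|\ne\emptyset$ is birationally rigid. **q.e.d.**

**(5.5) Remark.** The class group of $V_t$ is generated by the pull-back of a line and by the relative hyperplane class. Both are Cartier, so the small resolutions $X_t$ are not projective. Theorem (5.1) shows that any proof of the deformation invariance of rationality for projective threefolds must use projectivity in an essential way.
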